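\documentclass[onecolumn,pre,floatfix]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\ic}{\mathrm{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\gm}{\gamma_{\mathrm{max}}}

\begin{document}

\title{Trace formula for convex dielectric cavities:\\
complete Weyl series and periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A trace formula for the internal resonances of a two-dimensional dielectric
cavity is proved for every smooth boundary of positive curvature and for both
polarizations. The smoothed counting function has an asymptotic series to all
orders, whose coefficients are complex and are given by integrals of the
curvature. The real part of the perimeter coefficient is the one conjectured
by Bogomolny, Dubertrand and Schmit for TM modes and by Bogomolny and
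Dubertrand for TE modes. The curvature term, left open in those works, is found
in closed form. For TM modes it gives a correction to the mean resonance
width, and the constant term in the count of real parts is shown to involve
also the second moment of the widths. Periodic orbits enter the length spectrum
with the product of their Fresnel coefficients at positive lengths and, for TM
modes, with the inverse product at negative lengths.
\end{abstract}
\maketitle

\section{Introduction}

The spectrum of a closed billiard is tied to its geometry by a formula with two
parts \cite{BB,Gutz}. The smooth part is the Weyl series
\begin{equation}
\mathcal N_D(\lambda)=\frac{|\Omega|}{4\pi}\lambda^2-\frac{L}{4\pi}\lambda
+\frac16+\dots\ ,
\label{dir}
\end{equation}
written here for Dirichlet conditions in a smooth simply connected domain of
area $|\Omega|$ and perimeter $L$. Its further terms are integrals of the
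curvature \cite{SW}. The oscillating part is a sum over periodic orbits. For
convex billiards both parts are theorems \cite{AM,GM,Ivrii}.

A dielectric cavity has complex resonances in place of eigenvalues. Bogomolny,
Dubertrand and Schmit \cite{BDS} proposed a trace formula for its internal
resonances with TM polarization. They derived the area and perimeter terms for
the disk, conjectured them for other shapes, and weighted each periodic orbit by
its Fresnel coefficients. Their derivation cancels the external resonances
against those of the exterior Dirichlet problem, and they left the separation
of the two families at higher orders as an open problem. The formula was later
tested numerically and experimentally \cite{II,Bittner} and was extended, again
from the disk, to TE modes \cite{BD}. The higher Weyl terms were not computed.

Rigorous work on general convex cavities has given less detailed information.
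In the TM case, Cardoso, Popov and Vodev proved that the internal resonances
fill a strip with a resonance-free region below it \cite{CPV1}. They also
obtained the area term, with remainder $\mathcal O(k^{5/3+\varepsilon})$ in the
plane \cite{CPV2}. Galkowski \cite{Galk} bounded the strip by averages of the
reflection loss along rays. His bound on its depth is void when a Brewster
angle is present, as it is for TE modes.

Here the trace formula is proved for all smooth cavities of positive curvature,
with the whole Weyl series. As in \cite{SV,CPV2}, resonances are counted by the
argument principle for a determinant on the boundary. The difficulty is to
evaluate this determinant below the resonances. The exterior field cannot be
continued far downwards, and the interior field cannot be continued upwards. The
two obstructions occur, however, at different angles of incidence. We split the
logarithm of the determinant according to the angle and move each piece in the
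direction that is open to it. The external resonances never enter.

The determinant is introduced in Section~\ref{det} and the results are stated in
Section~\ref{results}. Section~\ref{operators} collects the known estimates
that we use and reduces the problem to two contour integrals. The Weyl series is
derived in Section~\ref{weyl}, the orbit terms in Section~\ref{orbits}, and the
consequences for resonance widths in Section~\ref{widths}. Nearly gliding rays
are treated in the Appendix.

\section{Boundary determinant}\label{det}

Let $\Omega$ be a bounded plane domain whose boundary is $C^\infty$, with arc
length $s$, outer normal $\nu$ and curvature $\kappa(s)>0$. The refractive index
is $n>1$ inside and $1$ outside. Resonances are the values of $k$ for which
\begin{equation}
(\Delta+n^2k^2)\Psi=0\ \text{ in }\Omega,\qquad
(\Delta+k^2)\Psi=0\ \text{ outside }\Omega
\end{equation}
has a nonzero outgoing solution which is continuous and obeys
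$\alpha\,\partial_\nu\Psi_{\rm in}=\partial_\nu\Psi_{\rm out}$. Here
\begin{equation}
\text{TM:}\quad \alpha=1,\ \ \xi_B=0;\qquad\qquad
\text{TE:}\quad \alpha=n^{-2},\ \ \xi_B=\frac{n}{\sqrt{n^2+1}}\ .
\end{equation}
A ray with angle of incidence $\theta$ has tangential momentum
$\xi=n\sin\theta$. Put $q=\sqrt{n^2-\xi^2}$ and $b=\sqrt{\xi^2-1}$, with
$b=-\ic\sqrt{1-\xi^2}$ for $|\xi|<1$. The Fresnel coefficient is
\begin{equation}
R(\xi)=\frac{\alpha q-\ic b}{\alpha q+\ic b}\ .
\end{equation}
The special directions are the gliding one, $|\xi|=n$, the critical one,
$|\xi|=1$, and for TE modes the Brewster one, $|\xi|=\xi_B$, where $R=0$.

Let $\Lambda_{\rm in}(k)$ send boundary values to $\partial_\nu\Psi$ for the
interior solution. Let $\Lambda_{\rm out}(k)$ send them to $-\partial_\nu\Psi$
for the outgoing exterior solution. Define
\begin{equation}
T(k)=\alpha\Lambda_{\rm in}(k)+\Lambda_{\rm out}(k),\qquad
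Z(k)=\det\big[T(k)W^{-1}\big],\qquad W=(1+\alpha)(1-\partial_s^2)^{1/2}.
\end{equation}
For fixed $k$ each of the two maps equals $(-\partial_s^2)^{1/2}$ up to an
operator of order $-1$. Hence $TW^{-1}-1$ has order $-2$ and is of trace class.

The operator $T^{-1}$ is the outgoing Green function restricted to the boundary,
and it is regular for real $k>0$. By the Gohberg--Sigal theorem \cite{GS},
wherever $\Lambda_{\rm out}$ is holomorphic the zeros of $Z$ are the resonances
and its poles are the points $\lambda_j/n$, where $\lambda_j^2$ are the
Dirichlet eigenvalues of $\Omega$. Both are counted with multiplicity.

\section{General form of the trace formula}\label{results}

The internal resonances are well defined by the following statement. Its TM
part is known \cite{CPV1,Galk}.

\medskip\noindent\textbf{Proposition.}
\emph{There is a constant $C$ such that, with $\gm(x)=C$ for TM and
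$\gm(x)=C\log x$ for TE, no resonance lies in
$\gm(\re k)\le-\im k\le M\log\re k$. Here $M$ is arbitrary and $\re k$ is large
enough, depending on $M$.}\medskip

Fix a large $k_0$. The internal resonances are the $k_j=x_j-\ic\gamma_j$ with
$x_j>k_0$ and $\gamma_j<\gm(x_j)$. For $f\in C_c^\infty(\mathbb R)$ and real $l$,
the length spectrum at frequency scale $K$ is
\begin{equation}
S_K(l)=\sum_j\tilde f(k_j/K)\,\e^{-\ic nlk_j},\qquad
\tilde f(x+\ic y)\sim\sum_{m\ge0}\frac{(\ic y)^m}{m!}f^{(m)}(x).
\label{S}
\end{equation}
The function $\tilde f$ is an almost analytic extension of $f$, that is,
$\bar\partial\tilde f=\mathcal O(|y|^\infty)$ \cite{DS}. A different choice of
extension changes $S_K$ by $\mathcal O(K^{-\infty})$.

The smooth part of the trace formula is the value at $l=0$. Give the derivative
$\kappa^{(i)}$ the weight $i+1$.

\medskip\noindent\textbf{Theorem 1.}
\emph{If $f$ is constant near $0$, then to all orders as $K\to\infty$}
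\begin{equation}
S_K(0)\sim-\int_0^\infty f'(x)\,\mathcal N(Kx)\,\ud x,\qquad
\mathcal N(k)=\frac{n^2|\Omega|}{4\pi}k^2+(\tilde r+\ic\tilde w)\frac{L}{4\pi}k
+c_0+N_0+\sum_{j\ge1}\frac{c_j}{k^j}\ .
\label{main}
\end{equation}
\emph{The integer $N_0$ depends on $k_0$. Each $c_j$ is the boundary integral of
a polynomial of weight $j+1$ in $\kappa,\kappa',\dots$, whose coefficients
depend only on $n$ and the polarization. The perimeter coefficients are}
\begin{equation}
\tilde r=n-\frac4\pi\int_1^n\arctan\frac{b}{\alpha q}\,\ud\xi+2\xi_B,\qquad
\tilde w=-\frac1\pi\int_{-1}^1\log|R(\xi)|\,\ud\xi\ ,
\label{perimeter}
\end{equation}
\emph{and the curvature terms are}
\begin{equation}
c_0^{\rm TM}=\frac23-\frac{n-\ic}{2\sqrt{n^2-1}}\ ,\qquad
c_0^{\rm TE}=\frac16-\frac1{2n\sqrt{n^2-1}}
+\frac{\ic}{2}\Big(\frac{n^2}{\sqrt{n^2-1}}+\frac{n^2+1}{n}\Big).
\label{curvature}
\end{equation}
\smallskip

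The coefficient $\tilde r$ is the one found for the disk in \cite{BDS,BD}, with
the Brewster resonances included in the TE case. The equality of
(\ref{perimeter}) with the expression in \cite{BDS} is shown in \cite{BD}.

For the oscillating part, let $p$ run over oriented periodic billiard orbits,
repetitions included. Denote by $l_p^\sharp$ the primitive length, by $M_p$ the
monodromy matrix, and by $R_p$ the product of $R$ over all bounces. Let $\mu_p$
be the Morse index of the length as a function of the bounce positions.

\medskip\noindent\textbf{Theorem 2.}
\emph{Let $f\in C_c^\infty(0,\infty)$, and let $l>0$ not be a multiple of $L$.
Suppose that each periodic orbit of length $l$ has $\det(M_p-1)\ne0$ and no
bounce at the critical angle. Then}
\begin{equation}
S_K(\pm l)=\frac{nK}{2\pi}\Big(\int f\,\ud x\Big)\sum_{p:\ l_p=l}
\frac{l_p^\sharp\,\big(R_p\,\e^{-\ic\pi\mu_p/2}\big)^{\pm1}}
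{|\det(M_p-1)|^{1/2}}+\mathcal O(1).
\label{osc}
\end{equation}
\emph{If there is no orbit of length $l$, then
$S_K(\pm l)=\mathcal O(K^{-\infty})$. The upper sign holds for both
polarizations and the lower sign for TM.}\medskip

The upper sign gives the Fresnel weights predicted in \cite{BDS,BD}. At negative
lengths the sum (\ref{S}) favors broad resonances, and leaky orbits are
enhanced rather than damped.

\section{Operators on the boundary}\label{operators}

\subsection{Known estimates}

Put $k=z/h$, $\xi=-\ic h\partial_s$, $A=h\Lambda_{\rm in}$,
$B=h\Lambda_{\rm out}$ and $\epsilon_h=h\log(1/h)$. We work in a window
$|\re z-1|<\delta$, $|\im z|\le h^\sigma$, where $\delta$ and $\sigma$ are small
and fixed and $h\to0$.

Let $a_\pm=\sqrt{\xi^2-n^2z^2}$ have positive real part for $\pm\im z>0$, and let
$b=\sqrt{\xi^2-z^2}$ have positive real part for $\im z>0$. Away from their
branch points these roots are continued across the real axis. At $z=1$ and
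$|\xi|<n$ one has $a_\pm=\mp\ic q$.

Let $y$ be the outward distance to the boundary and $J=1+\kappa y$. Substituting
$h\partial_y\Psi=A(y)\Psi$ in the interior equation gives
\begin{equation}
h\partial_yA+A^2+h\kappa J^{-1}A=(J^{-1}\xi)^2-n^2z^2 .
\end{equation}
The operator $-B$ obeys the same equation with $n=1$. At $y=0$ the formal
solutions have the symbols
\begin{equation}
A_\pm=a_\pm+h\kappa\frac{n^2z^2}{2a_\pm^2}+\dots,\qquad
B_0=b-h\kappa\frac{z^2}{2b^2}+\dots
\label{riccati}
\end{equation}
The term of order $h^j$ has weight $j$ in the curvature. Its coefficients are
polynomials in $\xi$, $z$ and $1/a_\pm$ (or $1/b$), and for $j\ge1$ they are
$\mathcal O(1/|\xi|)$ at infinity. We truncate the series at a high order. Below,
$\mathcal O(h^\infty)$ also covers errors whose order grows with the truncation.

The following facts are known. Norms are those of $L^2(\partial\Omega)$, and the
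errors in (iii) and (iv) are smoothing.
\begin{itemize}
\item[(i)] For each $\varepsilon>0$ there is $C$ such that
$\|A-a_\pm(\xi,\re z)\|\le\varepsilon$ for $Ch\le\pm\im z\le h^\sigma$ and small
$h$ (\cite{V18}, Theorem 1.1).
\item[(ii)] For each $M$, $B$ is holomorphic for $\im z\ge-M\epsilon_h$, and
$\|B-b(\xi,\re z)\|\to0$ uniformly for $|\im z|\le M\epsilon_h$ \cite{Sj,Galk}.
This uses $\kappa>0$.
\item[(iii)] On $\im z=\pm h^\sigma$ one has $A=A_\pm+\mathcal O(h^\infty)$, and
on $\im z=h^\sigma$ one has $B=B_0+\mathcal O(h^\infty)$. This is the
boundary-layer parametrix of \cite{V15}, which applies on either side of the
boundary. By the maximum principle, the estimate in (ii) therefore persists up
to $\im z=h^\sigma$.
\item[(iv)] Let $\psi(\xi)$ be a smooth cutoff. If it vanishes near $|\xi|=n$,
then for $\pm\im z\ge h$
\[
A\psi=A_\pm\psi+\mathcal O(h^{-C}\e^{-c|\im z|/h})+\mathcal O(h^\infty),
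\qquad c>0 .
\]
If it vanishes near $|\xi|=1$, then $B\psi=B_0\psi+\mathcal O(h^\infty)$ for
$\im z\ge-M\epsilon_h$. These are the WKB constructions at non-glancing angles
\cite{V18,Sj,Galk}. Since $A$ and $B$ equal their transposes, $\psi$ may also
stand on the left.
\end{itemize}

\subsection{The resonance-free region}

Set $\tau_\pm=\alpha a_\pm+b$. At $z=1$ the function $\tau_+$ has no zeros. In
the TM case neither has $\tau_-$. In the TE case $\tau_-$ has only the simple
zeros $\pm\xi_B$, because
\begin{equation}
b^2-\alpha^2a_\pm^2=(1-\alpha^2)(\xi^2-\xi_B^2z^2).
\label{brewster}
\end{equation}
Put $\beta=1$ for TM and $\beta=(\xi^2-\xi_B^2z^2)/(\xi^2+1)$ for TE. Choose
smooth even functions $g_+(\xi)$ and $g_0(\xi)$ without zeros, uniformly close to
$\tau_+$ and $\tau_-/\beta$ at $z=1$, and equal to them for $|\xi|>n+1$. With
$g_-=\beta g_0$, define $X_\pm$ by
\begin{equation}
hT=(1+X_\pm)\,g_\pm .
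\end{equation}
Let $V_+$ be the part $Ch\le\im z\le h^\sigma$ of the window, and let $V_-$ be
the part $-M\epsilon_h\le\im z\le-h\gm$. For small $\delta$ and large $C$,
\begin{equation}
\|X_\pm\|\le\tfrac13,\qquad \|X_\pm\|_1=\mathcal O(1/h)\qquad\text{in }V_\pm\ ,
\label{small}
\end{equation}
where $\|\cdot\|_1$ is the trace norm.

Indeed, the first bound follows from (i) and (ii) wherever $1/g_\pm$ is bounded.
There remains $X_-\psi$ in the TE case, with $\psi$ supported near $\pm\xi_B$.
There $|\beta|\ge c|\im z|$, so (iv) gives
\[
X_-\psi=(\tau_-/g_--1)\psi+\mathcal O(h/|\im z|)
\]
for $|\im z|\ge C\epsilon_h$. This is small because $\tau_-/\beta$ is continuous
in $(\xi,z)$. For the second bound, (iv) and (\ref{riccati}) show that
$X_\pm(1+\xi^2)$ is bounded, and $\|(1+\xi^2)^{-1}\|_1=\mathcal O(1/h)$.

Thus $T$ is invertible in $V_\pm$, with $\|T^{-1}\|=\mathcal O(1)$, and the
Proposition follows. This use of (i) was suggested in \cite{V18}, where an
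analogous logarithmic region is found for transmission eigenvalues.

Let $\xi_m=2\pi mh/L$ be the eigenvalues of $\xi$. We obtain branches $\Phi_\pm$
of $\log Z$ above and below the resonances:
\begin{equation}
\Phi_+=C_h+\tr\log(1+X_+),\qquad
\Phi_-=C_h+\sum_m\log\frac{g_-}{g_+}(\xi_m)+\tr\log(1+X_-).
\label{branches}
\end{equation}
Here $C_h=\sum_m\log[g_+/(hW)](\xi_m)$ does not depend on $z$. The scalar
logarithms are continuous in $\xi$ and vanish at infinity. The right-hand sides
are continuous in $h$ and are fixed modulo $2\pi\ic$ by $k=z/h$, so they depend
on $k$ alone. Also $\Phi_\pm=\mathcal O(|k|)$.

\subsection{Contour formula}

Let $\mathcal C_+$ and $\mathcal C_-$ be the curves $\im k=C$ and
$\im k=-\gm(\re k)$, starting at $\re k=k_0$. In a logarithmic neighborhood of
the real axis, $\|TW^{-1}-1\|_1$ is bounded by a power of $|k|$ and of the
inverse distance to the poles. So is $\log|Z|$ from above, while
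$\log|Z|\ge-\mathcal O(|k|)$ on $\mathcal C_+$.

Take disks of radius $\mathcal O(\log|k|)$ centered on $\mathcal C_+$, and
multiply $Z$ by the factors $k-\lambda_j/n$ that remove its poles there. Jensen's
formula and the Borel--Carath\'eodory inequality then give polynomial bounds on
the number of zeros and on the area integral of $|Z'/Z|$ between the two curves.

Put $F(k)=\tilde f(k/K)\e^{-\ic nlk}$. Between the curves
$\bar\partial F=\mathcal O(K^{-\infty})$. The Cauchy--Pompeiu formula therefore
gives
\begin{equation}
S_K(l)-S_K^D(l)=\frac1{2\pi\ic}\Big[\int_{\mathcal C_-}F\Phi_-'\,\ud k
-\int_{\mathcal C_+}F\Phi_+'\,\ud k\Big]+E_0+\mathcal O(K^{-\infty}).
\label{contour}
\end{equation}
Here $S^D_K$ is the sum (\ref{S}) over all the points $\lambda_j/n$. The term
$E_0$ comes from the edge $\re k=k_0$ and from the points $\lambda_j/n<k_0$. It
vanishes for large $K$ if $f=0$ near $0$.

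\section{Weyl's law}\label{weyl}

Set $l=0$. The sum $S_K^D(0)$ has the expansion (\ref{main}) with
$\mathcal N_D(nk)$ in place of $\mathcal N(k)$ \cite{SW,Ivrii}. Integrate
(\ref{contour}) by parts. For large $K$, $\tilde f(k/K)=f(0)$ on the edge, so the
end terms and $E_0$ add up to $f(0)$ times an integer, which is $N_0$.

The remaining integrals contain $f'$, which has compact support in $(0,\infty)$.
After a partition of unity and a rescaling, it suffices to expand
\begin{equation}
I_h(\phi)=\frac1{2\pi\ic}\Big[\int_-\tilde\phi(z)\Phi_-(z/h)\,\ud z
-\int_+\tilde\phi(z)\Phi_+(z/h)\,\ud z\Big]
\label{Ih}
\end{equation}
for $\phi$ supported near $1$, with the paths lying in $V_\mp$ as indicated.

We shall repeatedly use the following consequence of Stokes' formula. If $H(z)$
is holomorphic and polynomially bounded in $1/h$ between two paths in the window,
then $\int\tilde\phi H\,\ud z$ is the same on both paths up to
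$\mathcal O(h^\infty)$. In particular $C_h$ cancels from (\ref{Ih}). The upper
path can be raised to $\im z=h^\sigma$, where (iii) applies. The lower path needs
more care.

\subsection{Separation of the special directions}

Take the lower path on $\im z=-M\epsilon_h$ and write $X=X_-$. Call a quantity
negligible if it is $\mathcal O(h^N)$, where $N$ can be made arbitrarily large by
increasing $M$ and the truncation order.

Choose an even smooth partition $1=\chi_0+\chi_1+\chi_2$, with supports in
\[
|\xi|<1,\qquad \xi_B<|\xi|<n,\qquad |\xi|>1
\]
respectively. Let $\psi_j$ be supported in the same set as $\chi_j$ and equal to
$1$ near the support of $\chi_j$. These cutoffs are fixed before $\delta$. Define
\begin{align}
X_0&=\big[(\alpha A_-+B_0)g_-^{-1}-1\big]\psi_0,\nonumber\\
X_1&=\big[(\alpha A_-+B)g_-^{-1}-1\big]\psi_1,\label{models}\\
X_2&=\big[(\alpha A+B_0)g_-^{-1}-1\big]\psi_2 .\nonumber
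\end{align}
Each $X_j$ retains only one of the three singular objects $1/\beta$, $B$ and $A$.

\medskip\noindent\textbf{Lemma.}
\emph{On $\im z=-M\epsilon_h$ the difference
$\tr\log(1+X)-\sum_j\tr\chi_j\log(1+X_j)$ is negligible.}\medskip

\noindent\emph{Proof.} Let $G=(1+\vartheta X)^{-1}$ with $0\le\vartheta\le1$, so
that $\|G\|\le2$. Choose cutoffs
$\chi_j=\varphi_0,\varphi_1,\dots,\varphi_N=\psi_j$, each equal to $1$ near the
support of the preceding one. For $i\ge1$, $\varphi_i$ is constant near each
special direction. Apply (iv) to $\varphi_i$ minus the appropriate constant, once
for $A$ and once for $B$. It follows that $[X,\varphi_i]=[hT,\varphi_i]g_-^{-1}$
is, up to a negligible term, $h$ times a bounded pseudodifferential operator
concentrated on the support of $\varphi_i'$. On that support $\varphi_{i-1}=0$.
Since
\[
(1-\varphi_i)G\chi_j=[G,\varphi_i]\chi_j=-\vartheta G[X,\varphi_i]G\chi_j\ ,
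\]
we get
\[
\|(1-\varphi_i)G\chi_j\|\le Ch\,\|(1-\varphi_{i-1})G\chi_j\|+\text{negligible}.
\]
By induction $(1-\psi_j)G\chi_j$ is negligible.

The formula $\log(1+X)=\int_0^1XG\,\ud\vartheta$ and the resolvent identity give
\[
\big[\log(1+X)-\log(1+X\psi_j)\big]\chi_j
=\int_0^1(1+\vartheta X\psi_j)^{-1}X(1-\psi_j)G\chi_j\,\ud\vartheta .
\]
By (\ref{small}) this is negligible in trace norm. By (iv), so is $X\psi_j-X_j$.
Summing over $j$ proves the lemma. $\square$

\subsection{Displacement of the paths}

The operator $X_1$ contains neither the exact interior map nor a zero of $\beta$.
It is therefore holomorphic for $-M\epsilon_h\le\im z\le h^\sigma$, a band that
includes the real axis. The operators $X_0$ and $X_2$ do not contain the exact
exterior map, and they are holomorphic for $-h^\sigma\le\im z\le-M\epsilon_h$. In
these bands the proof of (\ref{small}) gives $\|X_j\|\le1/2$ and
$\|X_j\|_1=\mathcal O(1/h)$.

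We move the term $j=1$ of the lemma up to $\im z=h^\sigma$. We move the terms
$j=0,2$, and the sum over $m$ in (\ref{branches}), down to $\im z=-h^\sigma$.

On these lines (iii) makes every operator pseudodifferential. Its symbol is
singular only through powers of $1/|\im z|=h^{-\sigma}$. For small $\sigma$ the
symbolic calculus \cite{DS} applies to $(1+\vartheta X_j)^{-1}$, and hence to the
logarithm. Sums over $\xi_m$ equal the corresponding integrals up to
$\mathcal O(h^\infty)$, by Poisson summation. The leading symbols do not depend
on $s$, so the composition formula adds nothing at first order, and
\begin{equation}
\tr\chi_j\log(1+X_j)\sim\frac1{2\pi h}\iint\chi_j
\Big[\log\frac{\tau_-}{g_-}+h\kappa\,\omega_-+h^2(\dots)+\dots\Big]\ud s\,\ud\xi,
\qquad
\omega_\pm=\frac{z^2}{2\tau_\pm}\Big(\frac{\alpha n^2}{a_\pm^2}-\frac1{b^2}\Big).
\label{symbol}
\end{equation}
The same expansion, with the index $+$ and without $\chi_j$, holds for
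$\tr\log(1+X_+)$.

The coefficient of $h^{i-1}$ is a finite sum of boundary integrals of curvature
monomials of weight $i$, multiplied by functions of $z$. These functions do not
depend on the shape. Each is holomorphic on one side of the real axis and grows
there at most like a power of $1/|\im z|$. So each has a distributional boundary
value, and its integral against $\tilde\phi$ equals the pairing of that value
with $\phi$, up to $\mathcal O(h^\infty)$. As $M$ is arbitrary,
\begin{equation}
I_h(\phi)\sim\sum_{i\ge0}h^{i-1}\langle D_i,\phi\rangle
\end{equation}
with distributions $D_i(z)$.

Finally, $\Phi_\pm$ depend only on $z/h$. Rescaling $z$ and $h$ together shows
that $D_i$ is homogeneous of degree $1-i$, so $D_i=d_iz^{1-i}$. Adding
$\sum_i d_ik^{1-i}$ to $\mathcal N_D(nk)$ gives the series (\ref{main}), with
coefficients of the stated form.

\subsection{Perimeter and curvature terms}

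It remains to compute $d_0$ and $d_1$ at $z=1$. The displacements above fix how
singularities are passed. On the upper path $z=1+\ic0$ throughout. On the lower
path $z=1+\ic0$ at the critical direction, and $z=1-\ic0$ at the gliding and
Brewster directions.

At leading order the functions $g_\pm$ cancel. The ratio $\tau_-/\tau_+$ equals
$-R$ for $|\xi|<n$ and $1$ outside, so
\begin{equation}
d_0=\frac{L}{4\pi^2\ic}\int_{-n}^n\log(-R)\,\ud\xi .
\end{equation}
Followed inwards from $|\xi|=n$, the argument of $-R$ is $2\arctan(\alpha q/b)$
for $1<|\xi|<n$ and $\pi$ for $\xi_B<|\xi|<1$. In the TE case, (\ref{brewster})
with $z=1-\ic0$ shows that it becomes $2\pi$ for $|\xi|<\xi_B$. Adding the
Dirichlet term $-nL/4\pi$ gives (\ref{perimeter}).

At the next order $\oint\kappa\,\ud s=2\pi$, so
$d_1=(2\pi\ic)^{-1}\int(\omega_--\omega_+)\,\ud\xi$. Multiplying the numerator
and denominator of $\omega_\pm$ by $b-\alpha a_\pm$, one finds
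\begin{equation}
\omega_\pm=u(\xi)\Big(\frac1{a_\pm^2b}-\frac{\alpha}{a_\pm b^2}\Big),\qquad
u^{\rm TM}=\frac{\xi^2}{2},\qquad
u^{\rm TE}=\frac{n^4}{2(n^2+1)(\xi^2-\xi_B^2+\ic0)}\ .
\end{equation}
The function $\omega_+$ is regular at $\xi_B$, so the same prescription may be
used for both signs. Moreover
\[
a_-^{-2}-a_+^{-2}=-2\pi\ic\,\delta(\xi^2-n^2),\qquad
a_-^{-1}-a_+^{-1}=\frac{2}{\ic q}\,\mathbf 1_{|\xi|<n}\ ,
\]
and $b^2=\xi^2-1-\ic0$ in both terms. Hence
\begin{equation}
d_1=-\frac{u(n)}{n\sqrt{n^2-1}}
+\frac\alpha\pi\int_{-n}^n\frac{u(\xi)\,\ud\xi}{q\,(\xi^2-1-\ic0)}\ .
\label{d1}
\end{equation}
Partial fractions reduce this to
\[
\int_{-n}^n\frac{\ud\xi}{q}=\pi,\qquad
\int_{-n}^n\frac{\ud\xi}{q\,(\xi^2-v^2\mp\ic0)}=\pm\frac{\ic\pi}{v\sqrt{n^2-v^2}}
\qquad(0<v<n).
\]
The results are
\[
d_1^{\rm TM}=\frac12-\frac{n-\ic}{2\sqrt{n^2-1}}\ ,\qquad
d_1^{\rm TE}=-\frac1{2n\sqrt{n^2-1}}
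+\frac{\ic n^2}{2}\Big(\frac1{\sqrt{n^2-1}}+\frac{n^2+1}{n^3}\Big).
\]
Adding the Dirichlet constant $1/6$ gives (\ref{curvature}). This completes the
proof of Theorem~1.

The TE result can be checked against the unit disk. There the Brewster resonances
form a branch of density $2\xi_B$ and width $(n^2+1)^{3/2}/2n^2$ \cite{BD}.
Passing the Brewster pole on the other side should remove this branch. In
(\ref{d1}) it lowers $\im c_0$ by $(n^2+1)/n$, which is exactly the product of
the density and the width.

\section{Periodic orbit contribution}\label{orbits}

For $S_K(l)$ with $l>0$, lower the curve $\mathcal C_-$ in (\ref{contour}) to
depth $M\log K$. There $F=\mathcal O(K^{-nlM})$ and $\Phi_-'=\mathcal O(K)$, so
only $\mathcal C_+$ contributes. In the same way only $\mathcal C_-$ contributes
to $S_K(-l)$. We treat $\mathcal C_+$ first.

We have $\Phi_+'=\tr T'T^{-1}$. Regard functions of $k$, cut off at low
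frequency, as convolution operators in time, with time dependence $\e^{-\ic kt}$.
From now on $\xi$ denotes tangential momentum divided by frequency. Up to
$\mathcal O(K^{-\infty})$, the integral over $\mathcal C_+$ depends only on the
singularity of $\tr T'T^{-1}$ at $t=nl$. The uniform bound on $T^{-1}$ in $V_+$
implies that $T^{-1}$ is causal modulo smooth terms: a source which is smooth for
$t<t_0$ gives a solution which is smooth for $t<t_0$.

We split the trace according to $\xi$. For $|\xi|>n$ the operator $T$ is an
elliptic pseudodifferential operator, and it contributes only at $t=0$. The
Appendix shows that a thin zone $\big||\xi|-n\big|<\eta$ does not contribute at
$t=nl$. There remains a compact subset of $|\xi|<n$.

On that set define $T_\pm=\alpha A_\pm+B$. Away from $|\xi|=1$ these operators are
pseudodifferential. Near $|\xi|=1$ we use the Melrose--Taylor parametrix
\cite{Taylor}. It states that $B$ is conjugate, by an elliptic Fourier integral
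operator, to a pseudodifferential operator of type $(1/3,0)$ whose symbol is
small near the critical set. Since $A_\pm$ is elliptic there, $T_\pm$ have
inverses of the same type. Thus neither $T_+^{-1}$ nor
\[
\mathcal R=-T_+^{-1}T_-
\]
moves singularities. Away from the critical angle, $\mathcal R$ has principal
symbol $R(\xi)$.

Let $U$ send the boundary values of a wave emitted into the cavity to its
boundary values at the next impact. This is the transfer operator of \cite{Bog}.
It quantizes the billiard map, and its kernel is, to leading order,
\begin{equation}
U(s,s')\simeq\Big(\frac{\cos\theta'}{\cos\theta}\Big)^{1/2}
\Big(\frac{nk}{2\pi\ic}\,|\partial_s\partial_{s'}\ell|\Big)^{1/2}
\e^{\ic nk\ell(s,s')},
\label{U}
\end{equation}
where $\ell$ is the chord length. Adding the emitted and the arriving wave gives
$A(1+U)=A_++A_-U$, and therefore
\begin{equation}
hT(1+U)=T_+(1-\mathcal RU)
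\label{factor}
\end{equation}
modulo smoothing operators.

In a smooth convex billiard no ray makes infinitely many bounces in a finite time
\cite{Halpern}. By compactness there is $m_0$ such that every ray from our set
has traveled farther than $l+1$ after $m_0$ bounces. These rays also stay in a
compact subset of $|\xi|<n$ for that many bounces. By (\ref{factor}) and
causality, for sources in our set and up to time $n(l+1)$,
\begin{equation}
(hT)^{-1}=(1+U)\sum_{m<m_0}(\mathcal RU)^m\,T_+^{-1}
\label{series}
\end{equation}
modulo smooth terms.

Thus $T'T^{-1}$ is a finite sum of products of $U$, $U'$ and operators that do
not move singularities. The trace of such a product can be singular at $t=nl$
only if there is a periodic orbit of length $l$. Under the hypotheses of
Theorem~2 these orbits are finite in number, and our cutoff equals $1$ near all
their bounces. We may therefore drop it and permute factors under the trace. By
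(\ref{factor}), the part of $\Phi_+'$ with $m$ bounces is
\begin{equation}
-\frac1m\,\partial_k\,\tr\big[(\mathcal RU)^m-(-U)^m\big].
\label{bounces}
\end{equation}

We evaluate the traces by stationary phase. The ratios of cosines in (\ref{U})
cancel around a closed orbit. The Hessian of the total length has determinant
$\pm\det(M_p-1)\prod|\partial_s\partial_{s'}\ell|$ and signature $m-2\mu_p$. Hence
each fixed point of the $m$-th iterate of the billiard map contributes
\[
\frac{R_p\,\e^{\ic nkl-\ic\pi\mu_p/2}}{|\det(M_p-1)|^{1/2}}
\big(1+\mathcal O(1/k)\big)
\]
to $\tr(\mathcal RU)^m$. An orbit supplies $m\,l_p^\sharp/l$ fixed points, and
$\partial_k$ supplies a factor $\ic nl$.

Inserting (\ref{bounces}) in (\ref{contour}) gives, for $S_K(l)-S_K^D(l)$, the
right-hand side of (\ref{osc}) with $R_p$ replaced by $R_p-(-1)^m$. The Dirichlet
trace formula \cite{AM,GM,Bog} states that $S^D_K(\pm l)$ is (\ref{osc}) with
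$R_p=(-1)^m$, and that it is $\mathcal O(K^{-\infty})$ if there is no orbit. The
sum of the two proves Theorem~2 for the upper sign.

On $\mathcal C_-$ the inverse of $T$ is anticausal, by the bound in $V_-$. For TM
modes $T_-$ is elliptic everywhere, and (\ref{factor}) can be rewritten as
\[
hT(1+U^{-1})=T_-(1-\mathcal R^{-1}U^{-1}).
\]
The same argument then applies with $U^{-1}$ and $\mathcal R^{-1}$, and with rays
followed backwards. The phases and the Fresnel factors are inverted. The change
of sign produced by $\partial_k$ is compensated by the opposite sign of
$\mathcal C_-$ in (\ref{contour}). This proves the lower sign.

\section{Corrections due to resonance widths}\label{widths}

Consider TM modes, for which the $\gamma_j$ are bounded and the number of
$x_j<K$ is $\mathcal O(K^2)$ \cite{CPV2}. For real $f$, the Taylor expansion in
(\ref{S}) gives
\begin{equation}
S_K(0)=\sum_jf\Big(\frac{x_j}K\Big)
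-\frac{\ic}{K}\sum_j\gamma_jf'\Big(\frac{x_j}K\Big)
-\frac1{2K^2}\sum_j\gamma_j^2f''\Big(\frac{x_j}K\Big)+\mathcal O(K^{-1}).
\end{equation}

The imaginary part of Theorem~1 is therefore a sum rule. For every
$\phi\in C_c^\infty(0,\infty)$,
\begin{equation}
\sum_j\gamma_j\,\phi(x_j/K)=\int\phi(k/K)
\Big[\frac{\tilde wL}{4\pi}k+\frac1{2\sqrt{n^2-1}}\Big]\ud k+\mathcal O(1).
\label{sumrule}
\end{equation}
The first term is the mean reflection loss familiar from room acoustics, and the
second is its curvature correction. It follows that $\sum_j\gamma_j/x_j^2$
diverges. The sum of Lorentzians used in \cite{BDS} thus needs a cutoff, such as
the one in (\ref{S}).

The real part describes the ordinary staircase of the $x_j$. If $f=1$ near $0$,
\begin{align}
\sum_jf(x_j/K)={}&-\int_0^\infty f'(x)
\Big[\frac{n^2|\Omega|}{4\pi}(Kx)^2+\frac{\tilde rL}{4\pi}Kx\Big]\ud x
+\frac23-\frac{n}{2\sqrt{n^2-1}}+N_0\nonumber\\
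&+\frac1{2K^2}\sum_j\gamma_j^2f''(x_j/K)+\mathcal O(K^{-1}).
\label{real}
\end{align}
The last sum is bounded, so the conjectured two-term law holds on average with
remainder $\mathcal O(1)$.

This sum has the same order as the curvature term. Suppose that
$k^{-2}\sum_{x_j<k}\gamma_j^2$ has a limit $m_2$. The last sum in (\ref{real})
then tends to $m_2\int_0^\infty xf''\,\ud x=m_2$. The Cauchy--Schwarz inequality,
applied to the leading terms of (\ref{sumrule}) and (\ref{real}), gives
\begin{equation}
m_2\ge\frac{\tilde w^2}{16\pi n^2}\,\frac{L^2}{|\Omega|}\ .
\end{equation}
The constant of the mean staircase is then $\re c_0+N_0+m_2$. It exceeds the local
value by at least a fixed multiple of the isoperimetric ratio. This is the reason
for writing the Weyl series in terms of the complex $k_j$ and not of their real
parts.

\section{Conclusion}

For smooth cavities of positive curvature, the internal resonances can be
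separated from the external ones to all orders. Their smoothed counting function
is the local series (\ref{main}), with the perimeter coefficients
(\ref{perimeter}) and the curvature terms (\ref{curvature}). Their length
spectrum is given by the periodic orbit sum (\ref{osc}). This proves the main
predictions of \cite{BDS,BD} for such cavities and supplies the higher Weyl terms.

Some limits of the results should be kept in mind. Theorem~1 concerns smoothed
counts, and we do not prove an $o(k)$ remainder for the staircase itself. The
existence of the limit $m_2$ is not proved either. Theorem~2 does not cover
degenerate orbits, orbits at the critical angle, multiples of the perimeter, or
negative lengths for TE modes. Cavities with corners or with flat or concave
pieces lie outside the method, since estimate (ii) is not available for them.

\appendix
\section{Nearly gliding rays}

We show that, for small $\eta$, the zone $\big||\xi|-n\big|<\eta$ gives no
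singularity of $\tr T'T^{-1}$ at $t=nl$ when $l$ is not a multiple of $L$. The
argument is a positive commutator estimate of the kind used in \cite{MS,Hansen}.

Take a source concentrated near $t=0$, $s=s_0$, $\xi=n$. The case $\xi=-n$ is
symmetric. Fix a small $\eta'$. If $\eta$ is small enough, no ray starting with
$|\xi|\le n-\eta'$ reaches the zone within time $n(l+1)$. By (\ref{series}),
reciprocity and ellipticity, the boundary values of the solution are then
singular, up to that time, only for $\big||\xi|-n\big|<\eta'$. The part with $\xi$
near $-n$ has a smooth source and is smooth by causality.

The exterior field is evanescent. By propagation of singularities for the
Dirichlet problem \cite{AM,MS}, the interior field is singular only on nearly
gliding rays. Filter the field to frequencies $|hk-1|<\eta'$ and call the result
$\Psi$. After enlarging $\eta'$, which still tends to $0$ with $\eta$, the field
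$\Psi$ is concentrated modulo $\mathcal O(h^\infty)$ where
\[
|y|<\eta',\qquad |\ic h\partial_t-1|<\eta',\qquad |-\ic h\partial_s-n|<\eta' .
\]
Away from the source it obeys
$\rho_1\partial_t^2\Psi=\nabla\cdot(\rho_2\nabla\Psi)$, with
$(\rho_1,\rho_2)=(\alpha n^2,\alpha)$ inside and $(1,1)$ outside.

Let $d(t,s)$ be the distance along the boundary from $s$ to $s_0+t/n$. For a
small $\varepsilon>0$ and $t>-1/2$, put
\[
\Theta=\Theta_0(t)\,\Theta_1(d-\varepsilon t),\qquad
\Xi=-\partial_t\Theta-\frac1n\partial_s\Theta .
\]
Here $\Theta_0$ decreases strictly to zero at $t=n(l+1)$, and $\Theta_1$ increases
from $0$ to $1$ on $[\varepsilon,2\varepsilon]$. Then $\Theta$ vanishes near the
source, $\Xi>0$ wherever $\Theta>0$, and $|\partial_s\Theta|\le\Xi/\varepsilon$.
Near $t=-1/2$ the field is $\mathcal O(h^\infty)$ by causality.

Below, $\mathcal E$ denotes $h$ times the integral of $|\Psi|^2+|h\nabla\Psi|^2$
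over a slightly larger region than the support of $\Theta$, plus
$\mathcal O(h^\infty)$. The sharp G{\aa}rding inequality lets us replace
$\ic h\partial_t$ by $1$ and $-\ic h\partial_s$ by $n$ under the integrals, with
an error $\mathcal O(\eta')\int\Xi|\Psi|^2+\mathcal O(\mathcal E)$.

Multiply the equation by $h^2\Xi\bar\Psi$ and take the real part. This gives
\[
\int\Xi\big(\rho_2|h\nabla\Psi|^2-\rho_1|h\partial_t\Psi|^2\big)
=\mathcal O(\mathcal E).
\]
Since $\rho_2n^2-\rho_1$ is $0$ inside and $n^2-1$ outside, we obtain
\begin{equation}
\int_{\rm out}\Xi|\Psi|^2+\int\Xi|h\partial_y\Psi|^2
\le C\eta'\int\Xi|\Psi|^2+C\mathcal E .
\label{outside}
\end{equation}
Next multiply by $h\Theta\bar\Psi$ and take the imaginary part. This gives
\[
\Big|\int(\rho_1\partial_t\Theta+n\rho_2\partial_s\Theta)|\Psi|^2\Big|
\le C\eta'\int\Xi|\Psi|^2+C\mathcal E .
\]
The bracket equals $-\alpha n^2\Xi$ inside and is $\mathcal O(\Xi)$ outside. With
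(\ref{outside}), and with $\eta'$ small depending on $\varepsilon$, it follows
that
\[
\int\Xi\big(|\Psi|^2+|h\nabla\Psi|^2\big)\le C\mathcal E .
\]
Each use of this estimate gains a factor $h$ on a slightly smaller region.
Iterating, we find $\Psi=\mathcal O(h^\infty)$ outside
$d\le\varepsilon t+3\varepsilon$.

The operator $T'$ is the convolution with $\ic t$ times the kernel of $T$. It
moves these singularities only along nearly gliding Dirichlet rays, whose speed
along the boundary is close to $1/n$. Hence at $t=nl$ the singularities of
$T'T^{-1}$ applied to the source lie near $s=s_0+l$. This differs from $s_0$
modulo $L$, so the zone contributes a smooth function to the trace.

For $\mathcal C_-$, use the time reverse of the solution just described. Its
singularities stay in $|\xi|>1$, where by (iv) the outgoing and incoming exterior
maps agree modulo smoothing operators. It therefore solves the required equation
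up to a smooth error, and anticausality identifies it with the action of $T^{-1}$
on $\mathcal C_-$. The conclusion at $t=-nl$ follows.

\end{document}
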